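\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\VV}{\mathscr{V}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\newtheorem{theorem}{Theorem}[section]
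\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Transcendental Brauer groups in Manin's conjecture]
{Transcendental Brauer groups and the leading constant in Manin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Manin's conjecture, outside a thin set, for a class of smooth
compactifications over $\QQ$ of homogeneous spaces with finite nilpotent
stabilisers. The class contains varieties with arbitrarily large transcendental
Brauer group. The leading constant involves the order of the full Brauer group
modulo constants, as predicted by Loughran and Santens. In particular the
traditional form of Peyre's constant is incorrect for smooth almost Fano
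varieties, whichever thin set is removed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction} \label{sec:intro}

Manin's conjecture predicts how many rational points of bounded height lie on a
variety with positive anticanonical class. Recall that a smooth projective
geometrically integral variety $X$ over $\QQ$ is \emph{almost Fano} if $-K_X$ is
big, $\Pic \overline{X}$ is torsion free and
$\HH^1(X,\mathcal{O}_X)=\HH^2(X,\mathcal{O}_X)=0$. Let $H$ be the height attached
to an adelic metric on $-K_X$. For $\Omega \subset X(\QQ)$ put
$$N(\Omega,H,B)=\#\{x \in X(\QQ)\setminus \Omega : H(x)\leq B\}.$$
When $X(\QQ)$ is not thin, the conjecture \cite{FMT89,Pey95,BT95,Pey03} asks for a
thin set $\Omega$ such that
\begin{equation} \label{eqn:Manin}
N(\Omega,H,B) \sim \alpha(X)\,\beta(X)\,\tau_H(X(\Ad)^{\Br})\,B(\log B)^{\rho-1},
\quad \text{as } B\to\infty.
\end{equation}
Here $\rho$ is the rank of $\Pic X$, the measure $\tau_H$ is Peyre's Tamagawa
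measure, $X(\Ad)^{\Br}$ is the Brauer--Manin set, and
$$\alpha(X)=\frac{1}{(\rho-1)!}\int_{\Eff(X)^\vee}e^{-\langle -K_X,y\rangle}\,\mathrm{d}y,$$
where the lattice dual to $\Pic X$ has covolume $1$.

This paper is about the factor $\beta(X)$. Since the work of Batyrev and Tschinkel
\cite{BT95} it has usually been taken to be
\begin{equation} \label{eqn:beta_old}
\beta(X)=|\HH^1(\QQ,\Pic\overline{X})|=|\Br_1X/\Br\QQ|,
\end{equation}
where $\Br_1X=\ker(\Br X\to\Br\overline{X})$; see \cite[\S3.1.1]{BL19} for this
formulation in the almost Fano case. Guided by their work on Malle's conjecture,
Loughran and Santens \cite[Rem.~9.5]{LS24}, \cite[\S2.5]{LS26} have proposed instead
\begin{equation} \label{eqn:beta_new}
\beta(X)=|\Br X/\Br\QQ|.
\end{equation}
The two differ exactly when $X$ has a transcendental Brauer class.

As Santens points out in \cite{San23}, the known cases of \eqref{eqn:Manin} cannot
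separate the two formulae, since their transcendental Brauer groups vanish. This
is also true of the recent theorem of Takloo-Bighash, Tanimoto and Tschinkel
\cite{TTT26} on compactifications of algebraic groups and of certain homogeneous
spaces with connected stabilisers, all of which are geometrically rational. The
closest result that we know of is announced in \cite[\S2.5]{LS26}. According to
that announcement, forthcoming work of Chan, Koymans, Pagano, Rome and Santens
gives a \emph{singular} almost Fano variety with many more rational points than
\eqref{eqn:beta_old} allows.

We give smooth examples, and determine the asymptotic formula for them exactly.

\begin{theorem} \label{thm:examples}
For each $m\geq 1$ there is a unirational almost Fano variety $X$ over $\QQ$ with
$$\HH^1(\QQ,\Pic\overline{X})=0,\qquad
\Br X/\Br\QQ\cong\Br\overline{X}\cong(\ZZ/2\ZZ)^m,$$
and a thin set $\Omega\subset X(\QQ)$, such that for every anticanonical height $H$
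we have
$$N(\Omega,H,B)\sim 2^m\alpha(X)\,\tau_H(X(\Ad)^{\Br})\,B(\log B)^{\rho-1},
\quad\text{as }B\to\infty.$$
The same formula holds for every thin set containing $\Omega$. The closure of
$X(\QQ)$ in $X(\Ad)$ is $X(\Ad)^{\Br}$, and this is a proper subset of $X(\Ad)$.
\end{theorem}

Any thin set $\Omega'$ satisfies $N(\Omega',H,B)\geq N(\Omega\cup\Omega',H,B)$,
so we obtain the following.

\begin{corollary}
For these varieties, \eqref{eqn:Manin} holds with the constant
\eqref{eqn:beta_new}. With the constant \eqref{eqn:beta_old} it fails for every
anticanonical height and every choice of thin set.
\end{corollary}

\begin{remark}
The varieties in Theorem \ref{thm:examples} are not stably rational over $\Qb$.
Their anticanonical class is big and their effective cone over $\QQ$ is
simplicial. We do not claim that $-K_X$ is ample, so we do not settle the choice
between \eqref{eqn:beta_old} and \eqref{eqn:beta_new} within the narrower class of
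Fano varieties.
\end{remark}

Theorem \ref{thm:examples} comes from a general result on homogeneous spaces with
finite stabilisers. We consider the following data.
\begin{itemize}
\item A simply connected absolutely almost simple group $G$ over $\QQ$ with
$G(\RR)$ compact.
\item A finite subgroup $\Gamma\subset G(\QQ)$ such that $Z=[\Gamma,\Gamma]$ is
central in $\Gamma$ and $A=\Gamma/Z$ is an elementary abelian $2$-group.
\item A $\QQ$-torus $T\subset G$ which contains $Z$ and centralises $\Gamma$.
\end{itemize}
The variety $U=G/\Gamma$ carries a left action of $G$ and a right action of $T$.

\begin{definition} \label{def:admissible}
A smooth projective compactification $X$ of $U$ is \emph{admissible} if the
following hold.
\begin{enumerate}
\item[(A1)] The actions of $G$ and $T$ extend to $X$, and $X\setminus U$ is
geometrically a strict normal crossings divisor.
\item[(A2)] The inertia groups of the cover $G\to U$ above the geometrically
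irreducible components of $X\setminus U$ generate $\Gamma$.
\item[(A3)] The identity of $U$ extends to a morphism $X\to Y/\Gamma$, where $Y$
is a smooth projective bi-equivariant compactification of $G$ having a
geometrically irreducible boundary divisor $Y_0$ on which $\Gamma$ acts faithfully.
\end{enumerate}
\end{definition}

Such compactifications are plentiful. If $\Gamma$ is any finite group of
nilpotency class at most two which is generated by involutions, then for suitable
$G$ and $T$ every projective $G\times T$-equivariant compactification is dominated
by an admissible one (Proposition \ref{prop:existence}). Our main theorem is the
following.

\begin{theorem} \label{thm:main}
Let $X$ be an admissible compactification of $G/\Gamma$. Then $X$ is almost Fano,
and there is a thin set $\Omega\subset X(\QQ)$ with the following property. For
every anticanonical height $H$ and every continuous function $f:X(\Ad)\to\RR$,
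$$\lim_{B\to\infty}\frac{1}{B(\log B)^{\rho-1}}
\sum_{\substack{x\in X(\QQ)\setminus\Omega\\ H(x)\leq B}}f(x)
=\alpha(X)\,|\Br X/\Br\QQ|\int_{X(\Ad)^{\Br}}f\,\mathrm{d}\tau_H.$$
The same holds with $\Omega$ replaced by any larger thin set.
\end{theorem}

As in \cite{STT07,GMO08}, we view the counting function as a value of a function
on $G(\Ad)/G(\QQ)$ and decompose it spectrally. There are infinitely many
$G(\QQ)$-orbits on $U(\QQ)$ when $\Gamma\neq1$, indexed by homomorphisms from the
absolute Galois group to $\Gamma$. The trivial representation therefore
contributes a weighted count of number fields. (See \cite{Yas15} for a related
link between the conjectures of Manin and Malle.) For compactifications of groups
the Brauer group enters through automorphic characters \cite{Lou18,LTT20}. Our $G$
has no non-trivial automorphic character, and the Brauer group comes entirely
from the sum over orbits.

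We reduce that sum to a sum of Legendre symbols, indexed by the symplectic space
$A\times A^\vee$, and treat it with a variant of the method of linked variables of
Heath-Brown \cite{HB93} and Fouvry--Kl\"uners \cite{FK07}. The main terms
correspond to the graphs of alternating forms on $A$. These forms also describe
the transcendental Brauer classes, and Hilbert reciprocity turns each main term
into a sum of adelic height integrals twisted by such classes. The resulting
formula has the shape of the Brauer spectral expansion conjectured in \cite{LS26};
see \cite{KP23,MS26} for related work on nilpotent extensions. Finally, condition
(A3) supplies Hecke operators, which show that the rest of the spectrum is
negligible.

In \S\ref{sec:Brauer} we describe the relevant Brauer classes. In
\S\ref{sec:admissible} we study admissible compactifications and prove that they
exist. Theorem \ref{thm:main} is proved in \S\ref{sec:main}, and Theorem
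\ref{thm:examples} is deduced from it in \S\ref{sec:examples}.

\subsection{Notation and conventions} \label{sec:notation}
We write $\Ad$ for the adeles of $\QQ$, and $\Gal_K$ for the absolute Galois group
of a field $K$. Homomorphisms from $\Gal_K$ are continuous. The letters $p,q$
denote primes, and $\LL=\log B$. We let $\ee_v:(\Br\QQ_v)[2]\to\{\pm1\}$ be the
unique isomorphism.

Let $M$ be a finite $\FF_2$-vector space with dual $M^\vee$. In characteristic $0$
we identify $\HH^1(K,M)=\Hom(\Gal_K,M)$ with $K^*\otimes M$. The Hilbert symbol
gives a perfect pairing
$$\langle\ ,\ \rangle_v:\HH^1(\QQ_v,M)\times\HH^1(\QQ_v,M^\vee)\to\{\pm1\}.$$
For odd $p$, choose a non-square $n_p\in\ZZ_p^*$. The elements of $\HH^1(\QQ_p,M)$
are then
$$\psi_{a,u}=p\otimes a+n_p\otimes u,\qquad a,u\in M,$$
and the unramified ones are those with $a=0$.

Finite sets of places $S$ always contain $2$ and $\infty$. We put
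$M_S=\ZZ_S^*\otimes M$, where $\ZZ_S$ is the ring of $S$-integers. If $b\in M_S$,
or if $b$ is a class function on the Galois group of an extension unramified
outside $S$, then $b(p)$ denotes its value at a Frobenius element at $p\notin S$.
When a positive integer $h$ is understood we put $k_p=\ord_p h$ and $k_\infty=0$.

\section{Brauer groups} \label{sec:Brauer}

Let $G,\Gamma,Z,A,U$ be as in \S\ref{sec:intro}, and let $x_0\in U(\QQ)$ be the
identity coset. The commutator induces an alternating map $[\ ,\ ]:A\times A\to Z$
whose values generate $Z$. In particular $Z$ is an $\FF_2$-vector space. In this
section $X$ is any smooth projective compactification of $U$, and $\DD$ is the set
of irreducible components of $X\setminus U$. These are divisors, as $U$ is affine.

\subsection{Calculating the Brauer group}
Fix a basis $e_1,\dots,e_n$ of $A$. The $A$-torsor $G/Z\to U$ has a class
$(\psi_1,\dots,\psi_n)\in\HH^1(U,\ZZ/2\ZZ)^n$. Let $t_i\in\QQ(U)^*$ represent
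$\psi_i$ at the generic point. Let $\Alt(A)$ be the space of alternating forms
$A\times A\to\FF_2$. For $\beta\in\Alt(A)$ we put
$$\beta a=\beta(a,\cdot)\in A^\vee,\qquad
Q_\beta(a)=\sum_{i<j}\beta(e_i,e_j)a_ia_j.$$
Given also $c=(c_1,\dots,c_n)\in\HH^1(\QQ,A^\vee)$, define
\begin{equation} \label{eqn:theta}
\theta_{\beta,c}=\sum_{i<j}\beta(e_i,e_j)\,\psi_i\cup\psi_j
+\sum_i\psi_i\cup c_i\ \in\Br U.
\end{equation}
This class vanishes at $x_0$. We write $\Br_eX\cong\Br X/\Br\QQ$ for the subgroup
of $\Br X$ of classes which vanish at $x_0$. It is finite, because $\overline{X}$
is unirational. The geometric part of the next result is due to Bogomolov
\cite{Bog87} in the case of linear quotients, and we follow his argument.

\begin{proposition} \label{prop:Brauer}
The following hold.
\begin{enumerate}
\item The class $\theta_{\beta,c}$ is algebraic if and only if
$\beta=\xi\circ[\ ,\ ]$ for some $\xi\in Z^\vee$. Each algebraic class on $U$
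which vanishes at $x_0$ is $\theta_{0,c}$ for a unique $c$.
\item The homomorphism $(\beta,c)\mapsto\theta_{\beta,c}$ has kernel of order
$|Z|$. Each element of the kernel has $c_i\in\{\pm1\}$ for all $i$.
\item Each element of $\Br\overline{X}$ is the image of some $\theta_{\beta,0}$,
where $\beta$ vanishes on all pairs $(a,a')$ with $[a,a']=0$. Each element of
$\Br_eX$ has the form $\theta_{\beta,c}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\Qb[G]^*=\Qb^*$ and $\Pic\overline{G}=0$. The Hochschild--Serre spectral
sequence for $\overline{G}\to\overline{U}$ thus gives $\Pic\overline{U}=A^\vee$
and an exact sequence
\begin{equation} \label{eqn:HS}
0\to\HH^2(\Gamma,\Qb^*)\to\Br\overline{U}\to\Br\overline{G}.
\end{equation}
In particular $G/Z\to U$ is a universal torsor. Cup product with its class
identifies $\HH^1(\QQ,A^\vee)$ with $\Br_1U/\Br\QQ$ \cite[Thm.~4.1.1]{Sko01},
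which is the second assertion of (1). Taking commutators identifies
$\HH^2(A,\Qb^*)$ with $\Alt(A)$, and the image of $\theta_{\beta,c}$ in
$\Br\overline{U}$ is the inflation of $\beta$ to $\Gamma$. The kernel of inflation
is the image of the transgression $\xi\mapsto\xi\circ[\ ,\ ]$. This proves (1).

The transgression is injective. For (2) it therefore suffices to find, for each
$\beta=\xi\circ[\ ,\ ]$, signs $c_i$ with $\theta_{\beta,c}=0$. The push-out of
$\Gamma$ along $\xi$ has a class of the form $Q_\beta(a)+\sum_il_ia_i^2$ in the
space $\HH^2(A,\ZZ/2\ZZ)$ of quadratic forms. Its pull-back to $U$ vanishes, since
our $A$-torsor lifts to a $\Gamma$-torsor. As $(t_i,t_i)=(t_i,-1)$, we may take
$c_i=(-1)^{l_i}$.

Let $\theta\in\Br\overline{X}$. It vanishes on the rational variety $\overline{G}$,
so by \eqref{eqn:HS} it is the class of a central extension $\widetilde{\Gamma}$ of
$\Gamma$ by $\Qb^*$. Let $\Gamma_0\subset\Gamma$ be generated by two commuting
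elements. Centralisers of semi-simple elements of $\overline{G}$ are connected, so
$\Gamma_0$ lies in a maximal torus $T_0$. Then $\overline{G}/\Gamma_0$ is a torsor
under $T_0/\Gamma_0$ over $\overline{G}/T_0$, hence is rational. So $\theta$
vanishes on it, and \eqref{eqn:HS} for $\Gamma_0$ shows that $\widetilde{\Gamma}$
splits over $\Gamma_0$. Thus commuting elements of $\Gamma$ have commuting lifts.
In particular the preimage of $Z$ is central, and it is isomorphic to
$\Qb^*\times Z$ because $\Qb^*$ is divisible. Dividing by this copy of $Z$ shows
that $\widetilde{\Gamma}$ is inflated from $A$. This gives the first assertion of
(3), and the second follows from it and (1).
\end{proof}

\subsection{Residues and local invariants}
For $D\in\DD$ let $K_D$ be the algebraic closure of $\QQ$ in $\QQ(D)$, and put
$$a_D=\sum_i(\ord_Dt_i)\,e_i\in A.$$
This generates the image in $A$ of any inertia group above $D$. Hence (A2) implies
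that
\begin{equation} \label{eqn:span}
\text{the $a_D$ with $K_D=\QQ$ span $A$.}
\end{equation}
For $\chi\in A^\vee$ put $t_\chi=\prod_it_i^{\chi(e_i)}$. If $\chi(a_D)=0$ then
$t_\chi$ has even order along $D$, so it restricts to a square class $t_{\chi,D}$
in $\QQ(D)$. The formula for the tame symbol gives
\begin{equation} \label{eqn:residue}
\partial_D\theta_{\beta,c}=(-1)^{Q_\beta(a_D)}\cdot t_{\beta a_D,D}\cdot
\prod_ic_i^{\ord_Dt_i}\ \in\QQ(D)^*/\QQ(D)^{*2}.
\end{equation}
By purity, $\theta_{\beta,c}\in\Br X$ if and only if all these residues are trivial.

\begin{corollary} \label{cor:Br1}
If $X$ satisfies \textup{(A2)}, then $\Br_1X=\Br\QQ$ and
$\HH^1(\QQ,\Pic\overline{X})=0$.
\end{corollary}

\begin{proof}
If $\theta_{0,c}\in\Br X$, then \eqref{eqn:span} and \eqref{eqn:residue} force
$c=0$. Now apply Proposition \ref{prop:Brauer}(1).
\end{proof}

Let $K$ be a field containing $\QQ$. The fibre of $G\to U$ over $x\in U(K)$ defines
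$\varphi_x\in\Hom(\Gal_K,\Gamma)$ up to conjugacy. We write $\psi_x$ for its image
in $\HH^1(K,A)$. Formula \eqref{eqn:theta} defines
$\theta_{\beta,c}(\psi)\in\Br K$ for every $\psi\in\HH^1(K,A)$, and
$\theta_{\beta,c}(x)=\theta_{\beta,c}(\psi_x)$. If $p$ is odd and $c$ is unramified
at $p$, then the formula for the Hilbert symbol reads
\begin{equation} \label{eqn:local_inv}
\ee_p(\theta_{\beta,c}(\psi_{a,u}))
=(-1)^{\beta(a,u)+\frac{p-1}{2}Q_\beta(a)+c(p)(a)}.
\end{equation}

\section{Admissible compactifications} \label{sec:admissible}

Let $\omega$ be a non-zero invariant form of top degree on $G$. It is bi-invariant,
so it descends to a $G\times T$-invariant form on $U$, also written $\omega$.

\begin{proposition} \label{prop:Picard}
Let $X$ be admissible, and let $\kappa_D$ be the order of the pole of $\omega$ along
$D\in\DD$. Then $\kappa_D\geq1$, the classes of the $D\in\DD$ form a basis of
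$(\Pic X)\otimes\QQ$, and they generate $\Eff(X)$. The variety $X$ is almost Fano,
and
$$\rho=|\DD|,\qquad \alpha(X)=\frac{1}{|A|\,(\rho-1)!\prod_{D}\kappa_D}.$$
\end{proposition}

\begin{proof}
As $U$ has a rational point and no non-constant units over $\Qb$, we have
$\Pic U=A^\vee$ and an exact sequence
$0\to\bigoplus_D\ZZ D\to\Pic X\to A^\vee\to0$. The section $\omega^{-1}$ is the
wedge product of the vector fields given by a basis of the Lie algebra of $G$.
These are tangent to each $D$, so $\kappa_D\geq1$.

The functions $t\in\QQ[U]$ with $\ord_Dt>0$ form a $G$-submodule. If it contained
some $t\neq0$, then it would contain the average of $t^2$ over $G(\RR)$. This is a
positive constant, which is absurd. So $\ord_Dt\leq0$ for all non-zero
$t\in\QQ[U]$. Now let $D'\notin\DD$ be a prime divisor. Then $2D'|_U$ is the
divisor of some $t\in\QQ[U]$, and so $2D'\sim\sum_D(-\ord_Dt)D$ has non-negative
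coefficients. This determines $\Eff(X)$, and the formula for $\alpha(X)$ follows.
The class $-K_X=\sum_D\kappa_DD$ lies in the interior of $\Eff(X)$, hence is big.
The other conditions for $X$ to be almost Fano hold because $\overline{X}$ is
unirational.
\end{proof}

\begin{proposition} \label{prop:existence}
Let $\Gamma$ be a finite group of nilpotency class at most two which is generated
by involutions. Then there are $G$ and $T$ as in \S\ref{sec:intro} such that
$G/\Gamma$ has an admissible compactification. Moreover, every projective
$G\times T$-equivariant compactification is dominated by an admissible one.
\end{proposition}

\begin{proof}
The abelianisation of $\Gamma$ is clearly an elementary abelian $2$-group. Let
$V=\QQ[\Gamma]$ with its standard inner product, and let $\mathbb{H}$ be the
Hamilton quaternions over $\QQ$. Let $G$ be the unitary group of the positive
definite hermitian right $\mathbb{H}$-module $V\otimes\mathbb{H}$. Then $G(\RR)$ is
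compact and $\overline{G}=\mathrm{Sp}(P)$ for a symplectic space $P$. We have
$\Gamma\subset G(\QQ)$ and $-1\notin\Gamma$. Let $V=\bigoplus_\xi V_\xi$ be the
decomposition into eigenspaces for $Z$. The norm one torus of
$\QQ(i)\subset\mathbb{H}$ acts on $V_\xi\otimes\mathbb{H}$ by left multiplication.
Let $T$ be the product of these tori over all $\xi$. It centralises $\Gamma$ and
contains $Z$.

For $Y$ we take the flag variety from the doubling method \cite{GPR87}. This is the
$\QQ$-form, defined by our hermitian module, of the variety of Lagrangian subspaces
of $P\oplus P^-$, where $P^-$ is $P$ with its form negated. Taking graphs makes $Y$
a smooth projective bi-equivariant compactification of $G$. The boundary $Y_0$
consists of the Lagrangians which meet $P^-$ non-trivially. It is the image of the
variety of pairs consisting of a line in $P^-$ and a Lagrangian containing it, so
it is geometrically irreducible. A general point of $Y_0$ meets $P^-$ in a general
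line. An element of $\Gamma$ acting trivially on $Y_0$ is therefore a scalar, and
so is trivial.

Let $\gamma\in\Gamma$ be an involution. Geometrically, its fixed locus $Y^\gamma$
is the product of the Lagrangian Grassmannians of the two eigenspaces of
$(1,\gamma)$ on $P\oplus P^-$. So $Y^\gamma$ is non-empty, smooth and geometrically
irreducible. It is stable under $G\times T$ and disjoint from $G$. Let $Y'$ be the
normalised blow-up of $Y$ in the product of the ideal sheaves of all the
$Y^\gamma$. The actions of $G\times T$ and $\Gamma$ lift to $Y'$. Since $\gamma$
acts by $-1$ on the normal bundle of $Y^\gamma$, it acts trivially on the
exceptional divisor of the blow-up of $Y^\gamma$. As $Y'$ dominates this blow-up,
$\gamma$ lies in the inertia group of a geometrically irreducible divisor of $Y'$.

Let $X_1$ be a projective $G\times T$-equivariant compactification of $U$, for
example $Y/\Gamma$. Let $X$ be an equivariant projective log resolution
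\cite[Ch.~3]{Kol07} of the closure of $U$ in $X_1\times(Y'/\Gamma)$ which is an
isomorphism over $U$. Then (A1) and (A3) hold. As $Y'/\Gamma$ is normal, each of
its prime divisors has a birational strict transform in $X$. This gives (A2).
\end{proof}

\section{Rational points of bounded height} \label{sec:main}

We now prove Theorem \ref{thm:main}. Throughout, $X$ is admissible and $r=\dim X$.

\subsection{Set-up and heights} \label{sec:set-up}
For $D\in\DD$ and $\chi\in A^\vee$ we define a class function $\lambda_{D,\chi}$ on
$\Gal_\QQ$. Suppose that $\chi(a_D)=0$ and that $t_{\chi,D}$ is the class of an
element of $K_D^*$. This element defines a character of $\Gal_{K_D}$ of order at
most two, and we let $\lambda_{D,\chi}$ be the induced character of $\Gal_\QQ$. In
all other cases we put $\lambda_{D,\chi}=0$. Then $\lambda_{D,0}$ is a transitive
permutation character, so it has mean $1$, and
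$|\lambda_{D,\chi}|\leq\lambda_{D,0}$.

Fix a finite set of places $S_0$ which is large enough for the following to hold.
The groups $G$ and $T$, the varieties $X$ and $Y$, the actions and the maps above
all have good reduction outside $S_0$. The boundary of $X$ has relative normal
crossings over $\ZZ_{S_0}$, and the divisors of $\omega$ and of the $t_i$ have no
vertical components. The $\lambda_{D,\chi}$ are unramified outside $S_0$. Finally,
every element of $\Br_eX$ is $\theta_{\beta,c}$ for some $c\in A^\vee_{S_0}$.

Until \S\ref{sec:asymptotic} we use one particular metric on $-K_X$. Its local
heights and Tamagawa measures are
$$H_v=\|\omega^{-1}\|_v^{-1},\qquad \tau_v=H_v^{-1}|\omega|_v,$$
and we put $H=\prod_vH_v$ on $U(\Ad)$. For $p\notin S_0$ we use the metric of the
smooth model, and put $\mathsf{K}_p=G(\ZZ_p)$. Then $H_p=1$ exactly on $U(\ZZ_p)$.
For $p\in S_0$ we use any model metric, scaled so that $H_p$ takes values in
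$\{1,p,p^2,\dots\}$. By compactness of $X(\QQ_p)$, the function $H_p$ is invariant
under some compact open subgroup $\mathsf{K}_p\subset G(\QQ_p)$. The set $U(\RR)$
is a finite union of $G(\RR)$-orbits, so it is compact and equals $X(\RR)$. We take
$H_\infty=1$. Thus $H$ takes positive integer values.

Volumes on $G(\QQ_v)$ and $U(\QQ_v)$ are taken with respect to $|\omega|_v$. For
$p\notin S_0$ put $\nu_p=\vol G(\ZZ_p)=1+O(p^{-2})$. We use three standard facts
about simply connected groups \cite[Thms.~6.4, 6.6]{PR94}, \cite{Kot88}: the sets
$\HH^1(\QQ_p,G)$ are trivial, the map $\HH^1(\QQ,G)\to\HH^1(\RR,G)$ is bijective,
and $\vol(G(\Ad)/G(\QQ))=1$.

\subsection{Local height integrals}
Put $\delta=1/(8\max_D\kappa_D)$. We shall need to count with several different
weights, so we list the properties that they share.

\begin{definition} \label{def:weights}
Let $S\supset S_0$. A \emph{system of weights} $W$ for $S$ is a collection of real
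functions $W_v(\psi,k)$ of $\psi\in\HH^1(\QQ_v,A)$ and $k\in\ZZ_{\geq0}$ (with
$k=0$ if $v=\infty$), satisfying the conditions below. For $p\notin S$ write
$$W_p(\psi_{a,u},k)=\nu_p\sum_{\chi\in A^\vee}\widehat{W}_p(a,\chi;k)(-1)^{\chi(u)}.$$
\begin{enumerate}
\item[(W1)] For $p\in S$ we have $W_p(\psi,k)\ll p^{(1-\delta)k}$.
\item[(W2)] For $p\notin S$, the value $\widehat{W}_p(a,\chi;0)$ is $1$ if
$(a,\chi)=(0,0)$ and is $0$ otherwise.
\item[(W3)] There are class functions $\mu_{D,\chi}$ on the Galois group of a
number field unramified outside $S$, with $|\mu_{D,\chi}|\leq|\lambda_{D,\chi}|$,
such that for $p\notin S$
$$\sum_{k\geq1}p^{\delta k}\,\Bigg|\frac{\widehat{W}_p(a,\chi;k)}{p^k}
-\frac1p\sum_{\substack{D\in\DD\\ a_D=a,\ \kappa_D=k}}\mu_{D,\chi}(p)\Bigg|
\ll p^{-1-\delta}.$$
\end{enumerate}
We call $W$ \emph{deficient} if there is some $D\in\DD$ such that
$|\mu_{D,\beta a_D}|$ has mean less than $1$ for every $\beta\in\Alt(A)$.
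\end{definition}

A \emph{test function} for $S$ is a product $f=\prod_vf_v$ on $X(\Ad)$, where
$f_\infty\in\RR[U]$, each $f_p:X(\QQ_p)\to\RR$ is locally constant, and $f_p=1$ for
$p\notin S$. Put $f_{p,k}=f_p\cdot\one_{H_p=p^k}$ and $f_{\infty,0}=f_\infty$.

\begin{lemma} \label{lem:local}
Let $f$ be a test function for $S$. Then
\begin{equation} \label{eqn:Wf}
W^f_v(\psi,k)=|A|\int_{\{x\in U(\QQ_v)\,:\,\psi_x=\psi\}}f_{v,k}\,|\omega|_v
\end{equation}
is a system of weights for $S$, with $\mu_{D,\chi}=\lambda_{D,\chi}$.
\end{lemma}

\begin{proof}
We use the local coordinates of \cite[\S4.1]{CLT10}. Near a point of $X(\QQ_p)$ we
have
\begin{equation} \label{eqn:coordinates}
H_p\asymp\prod_i|y_i|_{F_i}^{-\kappa_i}.
\end{equation}
Here the $F_i$ are finite extensions of $\QQ_p$ with their normalised absolute
values, the $y_i\in F_i$ form part of a system of analytic coordinates, and each
$\kappa_i$ is one of the $\kappa_D$. So $H_p^\delta$ is $\tau_p$-integrable, which
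gives (W1).

Let $p\notin S$. By Lang's theorem, the $G(\ZZ_p)$-orbits on $U(\ZZ_p)$ correspond
to the conjugacy classes of unramified $\varphi\in\Hom(\Gal_{\QQ_p},\Gamma)$. The
orbit attached to $\varphi$ has volume $\nu_p/|C(\varphi)|$, where
$C(\varphi)\subset\Gamma$ is the centraliser of its image. This gives (W2).

For (W3), note that $\nu_pp^{-k}\widehat{W}^f_p(a,\chi;k)$ is the $\tau_p$-integral
of $(-1)^{\chi(u)}$ over those $x$ with $H_p(x)=p^k$ and $\psi_x$ of the form
$\psi_{a,u}$. There are $O(p^{r-j})$ points of $X(\FF_p)$ on exactly $j$ geometric
boundary components. On the residue disc of such a point \eqref{eqn:coordinates} is
an equality, the $F_i$ are unramified with degrees summing to $j$, and the $y_i$
range over the maximal ideals. The $\tau_p$-integral of $H_p^\delta$ over the disc
is thus $O(p^{-(r-j)-7j/8})$. When $j=1$, the part of the disc with
$\ord_py_1\geq2$ contributes $O(p^{-(r-1)-7/4})$. So, up to an error $O(p^{-7/4})$
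in (W3), we may restrict to points $x$ which meet a single geometric component,
with multiplicity one.

Such a component corresponds to some $D\in\DD$ and a prime $\mathfrak{p}\mid p$ of
$K_D$ of degree one. We have $H_p(x)=p^{\kappa_D}$ and $a=a_D$, and these points
have $\tau_p$-measure $p^{-r}(1-1/p)$ in each disc. Up to squares, $t_\chi$ is
locally the product of a unit and $y_1^{\chi(a_D)}$. If $\chi(a_D)=1$, then the
integral over each disc vanishes, as one sees by varying $y_1/p$ modulo $p$. If
$\chi(a_D)=0$, then $(-1)^{\chi(u)}$ is the quadratic character of $t_{\chi,D}$ at
the reduction of $x$. We apply the Lang--Weil estimate to the component and to the
double cover defined by $t_{\chi,D}$, and sum over $\mathfrak{p}$. The total for
$D$ is $\lambda_{D,\chi}(p)/p+O(p^{-3/2})$. As $\delta\kappa_D\leq1/8$, this proves
(W3).
\end{proof}

\subsection{Sums over multiquadratic extensions}
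Fix $S\supset S_0$. Each $\psi\in\HH^1(\QQ,A)$ can be written uniquely as
\begin{equation} \label{eqn:psi}
\psi=\psi_0+\sum_{p\notin S}p\otimes a_p,\qquad \psi_0\in A_S,\quad a_p\in A.
\end{equation}
We call $\psi$ \emph{$S$-generic} if the $a_p$ span $A$. For a system of weights
$W$ and $(\beta,c)\in\Alt(A)\times A_S^\vee$, put
\begin{align*}
\Sigma(W,B)&=\sum_{h\leq B}\ \sum_{\psi\ S\text{-generic}}\ \prod_vW_v(\psi,k_v),\\
I_{\beta,c}(W,B)&=\sum_{h\leq B}\ \prod_v\Bigg(\frac{1}{|A|}
\sum_{\psi\in\HH^1(\QQ_v,A)}W_v(\psi,k_v)\,\ee_v(\theta_{\beta,c}(\psi))\Bigg).
\end{align*}
By (W2) the sums are finite, and almost all factors in each product equal $\nu_p$.
The next result is the analytic core of the paper.

\begin{theorem} \label{thm:expansion}
For every system of weights $W$ for $S$ we have
$$\Sigma(W,B)=\sum_{(\beta,c)\in\Alt(A)\times A_S^\vee}I_{\beta,c}(W,B)
+O(B\LL^{\rho-3/2}).$$
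If $W$ is deficient, then $\Sigma(W,B)=o(B\LL^{\rho-1})$.
\end{theorem}

We need two lemmas for the proof.

\begin{lemma} \label{lem:Poisson}
Let $M$ be a finite $\FF_2$-vector space, let $F$ be a function on
$\prod_{v\in S}\HH^1(\QQ_v,M)$, and let
$y=\sum_{p\notin S}p\otimes y_p\in\HH^1(\QQ,M)$. Then
$$\sum_{m\in M_S}F(y+m)=\sum_{b\in M_S^\vee}\ \prod_{p\notin S}(-1)^{b(p)(y_p)}
\cdot\frac{1}{|M|^{|S|}}\sum_{(m_v)}F((m_v))\prod_{v\in S}\langle m_v,b\rangle_v.$$
\end{lemma}

\begin{proof}
The group $\prod_{v\in S}\HH^1(\QQ_v,M)$ has order $|M|^{2|S|}$, and $M_S$ embeds
in it as a subgroup of order $|M|^{|S|}$. By Hilbert reciprocity its annihilator is
$M_S^\vee$, and
$\prod_{v\in S}\langle y,b\rangle_v=\prod_{p\notin S}(-1)^{b(p)(y_p)}$ for
$b\in M_S^\vee$. The identity is now character orthogonality.
\end{proof}

\begin{lemma} \label{lem:bad}
Let $\mu$ be a class function on the Galois group of a number field $E$ unramified
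outside $S$. Fix $0<\varepsilon<1$ and $C\geq1$, and put
$z=\exp(\LL^\varepsilon)$. Let $\mathscr{B}$ be the set of squarefree $1<d\leq B$,
with no prime factor in $S$, such that
$$\Bigg|\sum_{p\leq y,\ p\notin S}\mu(p)\leg{d}{p}\Bigg|>y\LL^{-C}
\quad\text{for some }y\in[z,B].$$
Then $\sum_{d\in\mathscr{B}}1/d\ll\LL^{-C}$.
\end{lemma}

\begin{proof}
By Brauer induction, $\mu$ is a linear combination of characters induced from
finite order Hecke characters of subfields of $E$, unramified outside $S$. Their
twists by the quadratic character attached to $d$ are ramified above $d$, hence
non-trivial. The Siegel--Walfisz theorem for a fixed number field \cite{Gol70}
saves any power of $\log y$ in the sum of a non-trivial ray class character over
primes of norm at most $y$, provided that the conductor has norm at most a fixed
power of $\log y$. As $\LL\leq(\log y)^{1/\varepsilon}$, the set $\mathscr{B}$ has
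no element $d\leq\LL^{18C+18}$ once $B$ is large.

For larger $d$ we use the bound \cite[Lem.~2]{FI10}
$$\sum_{d\leq R}\sum_{l\leq y}a_db_l\leg{d}{l}
\ll Ry\,(R^{-1/6}+y^{-1/6})(\log 3Ry)^{7/6},$$
valid for bounded coefficients supported on odd squarefree integers. Choose
$O(\LL^{C+1})$ points of $[z,B]$ in geometric progression, so closely spaced that
for each $d\in\mathscr{B}$ the sum in the statement exceeds $\frac12y\LL^{-C}$ in
absolute value at one of these points $y$. For $R\leq B$ we obtain
$$\#(\mathscr{B}\cap(R,2R])\ll R\,\LL^{2C+3}(R^{-1/6}+z^{-1/6}).$$
The result follows on summing over dyadic $R\geq\LL^{18C+18}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
\textbf{Step $0$: Configurations.}
A \emph{configuration} $\nn$ consists of a positive integer $h$, its
\emph{height}, together with a \emph{label} $\ell_p=(a_p,\chi_p)\in A\times A^\vee$
for each $p\mid h$ with $p\notin S$. We call these $p$ the primes of $\nn$, and say
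that $\nn$ is \emph{generic} if the $a_p$ span $A$. We insert \eqref{eqn:psi} and
the expansion of each $W_p$ into $\Sigma(W,B)$. This shows that $\Sigma(W,B)$ is
the sum, over the generic configurations of height at most $B$, of
\begin{equation} \label{eqn:Theta}
\Theta(\nn)=\prod_{p\notin S}\nu_p\cdot\sum_{\psi_0\in A_S}\
\prod_{v\in S}W_v(\psi,k_v)\prod_{p\text{ of }\nn}
\widehat{W}_p(\ell_p;k_p)(-1)^{\chi_p(u_p)}.
\end{equation}
Here $\psi$ is given by \eqref{eqn:psi}, with $a_p=0$ for $p\nmid h$, and
$\psi_{a_p,u_p}$ is its restriction to $\QQ_p$. Explicitly,
\begin{equation} \label{eqn:Legendre}
(-1)^{\chi_p(u_p)}=(-1)^{\chi_p(\psi_0(p))}
\prod_{\substack{q\text{ of }\nn\\ q\neq p}}\leg{q}{p}^{\chi_p(a_q)}.
\end{equation}

We give $A\times A^\vee$ the symplectic form
$((a,\chi),(a',\chi'))\mapsto\chi(a')+\chi'(a)$, and call two labels \emph{linked}
if they are not orthogonal. For $\beta\in\Alt(A)$ the graph
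$L_\beta=\{(a,\beta a):a\in A\}$ is a Lagrangian subspace.

\smallskip
\textbf{Step $1$: An upper bound.}
By (W1) we have $\Theta(\nn)\ll\|\nn\|$, where
$$\|\nn\|=\prod_{p\in S}p^{(1-\delta)k_p}
\prod_{p\text{ of }\nn}|\widehat{W}_p(\ell_p;k_p)|.$$
By (W3) there is $C_0\geq1$ such that
\begin{equation} \label{eqn:C0}
\sum_\ell\sum_{k\geq1}\frac{|\widehat{W}_p(\ell;k)|}{p^k}\leq\frac{C_0}{p}
\quad(p\notin S),
\qquad\text{and hence}\qquad
\sum_{\nn:\ h\leq B}\frac{\|\nn\|}{h}\ll\LL^{C_0}.
\end{equation}
For a set $\Lambda$ of labels put
$$\mathfrak{m}(\Lambda)=\sum_{(a,\chi)\in\Lambda}\ \sum_{D:\ a_D=a}
\operatorname{mean}|\mu_{D,\chi}|.$$
We claim that, uniformly for $1\leq z\leq B$,
\begin{equation} \label{eqn:upper}
\sum_{\substack{\nn:\ h\leq B\\ \ell_p\in\Lambda\text{ for all }p>z}}\|\nn\|
\ll B\LL^{\mathfrak{m}(\Lambda)-1}(\log 3z)^{C_0}.
\end{equation}
Indeed, the left hand side is $\sum_{h\leq B}g(h)$ for a multiplicative function
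$g\geq0$. By (W1), (W3) and Chebyshev's bound we have
$\sum_{p^k\leq y}g(p^k)\log p^k\ll y$. Using
$\LL\leq B/h+\sum_{p^k\parallel h}\log p^k$, we deduce that
$$\LL\sum_{h\leq B}g(h)\ll B\sum_{h\leq B}\frac{g(h)}{h}
\leq B\exp\Bigg(\sum_{p\leq B}\sum_{k\geq1}\frac{g(p^k)}{p^k}\Bigg).$$
The claim follows from \eqref{eqn:C0} for $p\leq z$, and from (W3) and the
Chebotarev density theorem for $p>z$.

From now on $z=\exp(\LL^{1/(2C_0)})$, so that $(\log 3z)^{C_0}\ll\LL^{1/2}$. The
\emph{type} of $\nn$ is the pair $(\Lambda,\Lambda')$, where $\Lambda'$ is the set
of all its labels and $\Lambda\subset\Lambda'$ is the set of labels of its primes
$p>z$. There are finitely many types, and whether $\nn$ is generic depends only on
its type.

\smallskip
\textbf{Step $2$: Linked types.}
Fix a type in which some $\ell\in\Lambda$ is linked to an element of $\Lambda'$. We
show that it contributes $O(B\LL^{-1})$.

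Given $\nn$ of this type, let $p$ be its largest prime with label $\ell$, and put
$k=k_p$. Deleting $p$ leaves a configuration $\nn'$ of height $h'=h/p^k$. Suppose
that $\nn'$ arises in this way. Then the corresponding pairs $(p,k)$ are exactly
those with $k\geq1$, $p^k\leq B/h'$, $p\notin S$ and $p\nmid h'$, for which $p$
exceeds both $z$ and all primes of $\nn'$ with label $\ell$. Let $d>1$ be the
product of the primes of $\nn'$ whose labels are linked to $\ell$. By
\eqref{eqn:Theta}, \eqref{eqn:Legendre} and quadratic reciprocity,
$$\Theta(\nn)=\widehat{W}_p(\ell;k)\leg{d}{p}\Phi_{\nn'}(p),$$
where $\Phi_{\nn'}(p)\ll\|\nn'\|$ depends only on $\nn'$ and on the square classes
of $p$ in the $\QQ_v$ with $v\in S$. So $\Phi_{\nn'}(p)$ is a linear combination of
the symbols $\leg{\epsilon}{p}$, for $\epsilon\in\ZZ_S^*/\ZZ_S^{*2}$, with
coefficients $O(\|\nn'\|)$.

Let $C$ be large. Apply Lemma \ref{lem:bad} to each of the class functions
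$\mu_{D,\chi}(p)\leg{\epsilon}{p}$, and let $\mathscr{B}$ be the union of the
resulting sets. Suppose that $d\notin\mathscr{B}$, and sum over $(p,k)$ using (W3).
The error term in (W3) contributes $O(\|\nn'\|(B/h')z^{-\delta})$. In the main term
we may drop the condition $p\nmid h'$ at a cost of $O(\|\nn'\|(B/h')\LL/z)$. There
remain sums of $p^{\kappa_D-1}\mu_{D,\chi}(p)\leg{\epsilon d}{p}$ over subintervals
of $(z,(B/h')^{1/\kappa_D}]$, which are $O((B/h')\LL^{-C})$ by partial summation.
By \eqref{eqn:C0}, the configurations with $d\notin\mathscr{B}$ contribute
$O(B\LL^{C_0-C})$ in total.

By \eqref{eqn:C0} and the Cauchy--Schwarz inequality, those with
$d\in\mathscr{B}$ contribute
$$\ll B\sum_{\substack{\nn:\ h\leq B\\ d\in\mathscr{B}}}\frac{\|\nn\|}{h}
\ll B\LL^{C_0}\sum_{d\in\mathscr{B}}\prod_{q\mid d}\frac{C_0}{q}
\ll B\LL^{C_0+C_0^2/2-C/2}.$$
Both bounds are $O(B\LL^{-1})$ for large $C$.

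\smallskip
\textbf{Step $3$: Unlinked types.}
Next fix a generic type with $\Lambda$ orthogonal to $\Lambda'$, such that
$\Lambda'$ lies in no $L_\beta$. We claim that
$\mathfrak{m}(\Lambda)\leq\rho-1$. By \eqref{eqn:upper}, the type then contributes
$O(B\LL^{\rho-3/2})$.

If $(a,\chi)$ and $(a,\chi')$ lie in $\Lambda$, then $\chi-\chi'$ kills the first
coordinates of $\Lambda'$. These span $A$, so $\chi=\chi'$. Hence each of the
$\rho$ divisors $D$ contributes at most $1$ to $\mathfrak{m}(\Lambda)$. We may
therefore assume that every $a_D$ is the first coordinate of an element of
$\Lambda$. By \eqref{eqn:span}, the span of $\Lambda$ then surjects onto $A$. It is
isotropic, so it is Lagrangian and is the graph of a symmetric bilinear form
$\beta$. Being Lagrangian, it contains $\Lambda'$. So $\beta$ is not alternating,
and the linear form $a\mapsto\beta(a,a)$ is non-zero on some $a_D$. For this $D$ we
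have $\lambda_{D,\beta(a_D,\cdot)}=0$ by definition, which proves the claim.

\smallskip
\textbf{Step $4$: The main terms.}
We are left with the generic configurations whose labels all lie in some $L_\beta$.
This $\beta$ is unique. Let $\Sigma_\beta$ be the sum of $\Theta(\nn)$ over all
configurations of height at most $B$ with labels in $L_\beta$, generic or not. The
labels of a non-generic one lie in the part $\Lambda$ of $L_\beta$ above some
hyperplane of $A$, and $\mathfrak{m}(\Lambda)\leq\rho-1$ by \eqref{eqn:span}. So
\eqref{eqn:upper} gives
$$\Sigma(W,B)=\sum_\beta\Sigma_\beta+O(B\LL^{\rho-3/2}).$$
If $W$ is deficient then $\mathfrak{m}(L_\beta)<\rho$ for all $\beta$, and
\eqref{eqn:upper} with $z=1$ gives $\Sigma_\beta=o(B\LL^{\rho-1})$.

It remains to identify $\Sigma_\beta$. When $\chi_p=\beta a_p$ for all $p$, formula
\eqref{eqn:local_inv} and Hilbert reciprocity for $\theta_{\beta,0}(\psi)$ give
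$$\prod_{p\text{ of }\nn}(-1)^{\chi_p(u_p)}
=\prod_{v\in S}\ee_v(\theta_{\beta,0}(\psi))
\prod_{p\text{ of }\nn}(-1)^{\frac{p-1}{2}Q_\beta(a_p)}.$$
We insert this into \eqref{eqn:Theta} and apply Lemma \ref{lem:Poisson} to the sum
over $\psi_0$. We find that $\Theta(\nn)$ is the sum over $c\in A_S^\vee$ of
$$\prod_{v\in S}\Bigg(\frac{1}{|A|}\sum_{\psi}W_v(\psi,k_v)\,
\ee_v(\theta_{\beta,c}(\psi))\Bigg)
\prod_{p\notin S}\nu_p\widehat{W}_p(a_p,\beta a_p;k_p)
(-1)^{\frac{p-1}{2}Q_\beta(a_p)+c(p)(a_p)}.$$
By \eqref{eqn:local_inv} again, the sum over $a_p$ of the factor at $p$ is the
factor at $p$ in $I_{\beta,c}(W,B)$. Hence $\Sigma_\beta=\sum_cI_{\beta,c}(W,B)$.
\end{proof}

\subsection{Lifting to \texorpdfstring{$\Gamma$}{Gamma}}
Let $f$ be a test function for $S$. For any field $K\supset\QQ$, two points
$x,x'\in U(K)$ lie in the same $G(K)$-orbit if and only if $\varphi_x$ and
$\varphi_{x'}$ are conjugate. The stabiliser of $x$ in $G(K)$ is isomorphic to
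$C(\varphi_x)$. For $\varphi\in\Hom(\Gal_{\QQ_v},\Gamma)$ we put
$$w_v^f(\varphi,k)=\int_{G(\QQ_v)}f_{v,k}(gx)\,\mathrm{d}g$$
if $\varphi$ is conjugate to $\varphi_x$ for some $x\in U(\QQ_v)$, and
$w_v^f(\varphi,k)=0$ otherwise. The map $g\mapsto gx$ has fibres of size
$|C(\varphi)|$, and $\varphi$ has $|\Gamma|/|C(\varphi)|$ conjugates. So the
weights \eqref{eqn:Wf} satisfy
\begin{equation} \label{eqn:push}
W^f_v(\psi,k)=\frac{1}{|Z|}\sum_{\varphi\mapsto\psi}w^f_v(\varphi,k).
\end{equation}

\begin{lemma} \label{lem:invariance}
Let $p\notin S$. Then $w_p^f(\varphi,k)$ is non-negative. It is unchanged when
$\varphi$ is conjugated, or multiplied by an unramified element of
$\HH^1(\QQ_p,Z)$. Moreover $w_p^f(\varphi,0)$ equals $\nu_p$ if $\varphi$ is
unramified and $0$ otherwise.
\end{lemma}

\begin{proof}
Given the proof of (W2), only the invariance under an unramified
$\zeta\in\HH^1(\QQ_p,Z)$ needs an argument. By Lang's theorem there is
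$t\in T(\ZZ_p^{\mathrm{nr}})$ with $t^{-1}\sigma(t)=\zeta(\sigma)$ for all
$\sigma$. As $Z$ acts trivially on $X$, right translation by $t$ is an automorphism
of the model of $X$ over $\ZZ_p$. It preserves $\omega$, hence $H_p$, and commutes
with $G$. It replaces $\varphi_x$ by $\varphi_x\zeta$, as required.
\end{proof}

We sum over central twists by Poisson summation, in the manner of \cite{AO21}.

\begin{lemma} \label{lem:lift}
Let $w_v(\varphi,k)$ be real functions which have the properties in Lemma
\ref{lem:invariance} for $p\notin S$, and define $W_v$ from $w_v$ as in
\eqref{eqn:push}. For $b\in Z_S^\vee$ and $v\in S$, define $W_v^b$ in the same way
from $|w_v|$. For $p\notin S$ put
$$W_p^b(\psi_{a,u},k)=\begin{cases}W_p(\psi_{a,u},k),&
\text{if $b(p)$ kills $[a,A]$},\\ 0,&\text{otherwise}.\end{cases}$$
Then for all $\psi\in\HH^1(\QQ,A)$ and all $h$ we have
$$\Bigg|\sum_{\substack{\varphi\in\Hom(\Gal_\QQ,\Gamma)\\ \varphi\mapsto\psi}}
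\prod_vw_v(\varphi,k_v)-\prod_vW_v(\psi,k_v)\Bigg|
\leq\sum_{0\neq b\in Z_S^\vee}\prod_vW_v^b(\psi,k_v).$$
In particular, if all the $w_v$ are non-negative, then the sum over $\varphi$ is at
most $|Z|^{|S|}\prod_vW_v(\psi,k_v)$.
\end{lemma}

\begin{proof}
The obstruction to lifting $\psi$ lies in $\HH^2(\QQ,Z)=(\Br\QQ)[2]\otimes Z$,
which satisfies the Hasse principle. If $\psi$ has no lift, then it has none over
some $\QQ_v$, and the left hand side vanishes. Otherwise fix a lift $\varphi_0$.
The lifts are the $\varphi_0\zeta$ with
$\zeta=\zeta_0+\sum_{p\notin S}p\otimes y_p$, where $\zeta_0\in Z_S$ and
$y_p\in Z$. For $p\notin S$ the value $w_p(\varphi_0\zeta,k_p)$ depends only on
$y_p$. We apply Lemma \ref{lem:Poisson} to the sum over $\zeta_0$, and then sum
over the $y_p$. This gives
$$\sum_{\varphi\mapsto\psi}\prod_vw_v(\varphi,k_v)
=\sum_{b\in Z_S^\vee}\prod_v\Bigg(\frac{1}{|Z|}\sum_{\zeta\in\HH^1(\QQ_v,Z)}
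w_v(\varphi_0\zeta,k_v)\langle\zeta,b\rangle_v\Bigg).$$
The term $b=0$ is $\prod_vW_v(\psi,k_v)$. Suppose that $\psi$ restricts to
$\psi_{a,u}$ at $p\notin S$. Conjugation by an element above $a'\in A$ multiplies
each local lift by the image of $\psi_{a,u}$ under $[\,\cdot\,,a']:A\to Z$. So the
factor at $p$ is unchanged when multiplied by $(-1)^{b(p)([a,a'])}$. It therefore
vanishes unless $b(p)$ kills $[a,A]$, and the triangle inequality finishes the
proof.
\end{proof}

\subsection{Twisted height integrals}
For $\theta=\theta_{\beta,c}$ and $x\in U(\Ad)$ put
$\ee_\theta(x)=\prod_v\ee_v(\theta(x_v))$. By \eqref{eqn:Wf} we have
\begin{equation} \label{eqn:I}
I_{\beta,c}(W^f,B)=\int_{\{x\in U(\Ad)\,:\,H(x)\leq B\}}f\,\ee_\theta\,|\omega|.
\end{equation}
We regularise this using the $L$-functions of the residues of $\theta$, as is done
for algebraic classes on groups in \cite{Lou18,LTT20}.

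\begin{lemma} \label{lem:integrals}
Let $(\beta,c)\in\Alt(A)\times A_S^\vee$ and $\theta=\theta_{\beta,c}$. If
$\theta\notin\Br X$, then \eqref{eqn:I} is $o(B\LL^{\rho-1})$. If $\theta\in\Br X$,
then it equals
$$\Bigg(|A|\,\alpha(X)\int_{X(\Ad)}f\,\ee_\theta\,\mathrm{d}\tau_H+o(1)\Bigg)
B\LL^{\rho-1}.$$
\end{lemma}

\begin{proof}
The Dirichlet series $\mathcal{Z}(s)=\int_{U(\Ad)}f\,\ee_\theta H^{-s}|\omega|$ is
an Euler product. By Lemma \ref{lem:local}, each factor is holomorphic for
$\re s>1-\delta$. Let $L_D(s)$ be the Hecke $L$-function over $K_D$ attached to
$\partial_D\theta$ if this residue comes from $K_D^*$, and let $L_D(s)=1$
otherwise. Let $l_D(p)$ be its $p$th Dirichlet coefficient. For $p\notin S$,
formula \eqref{eqn:residue} gives
$$l_D(p)=\lambda_{D,\beta a_D}(p)\,(-1)^{\frac{p-1}{2}Q_\beta(a_D)+c(p)(a_D)}.$$
So by \eqref{eqn:local_inv} and Lemma \ref{lem:local} the Euler factor at $p$ is
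$$1+\sum_{D}\frac{l_D(p)}{p^{1+\kappa_D(s-1)}}+O(p^{-1-\delta}),
\qquad \re s>1-\delta.$$
Thus $\mathcal{Z}(s)$ is $\prod_DL_D(1+\kappa_D(s-1))$ times an Euler product which
converges absolutely for $\re s>1-\delta$. In this region its only possible pole is
at $s=1$, of order at most the number of $D$ with trivial residue. Hence
$\lim_{s\to1}(s-1)^\rho\mathcal{Z}(s)=0$ if $\theta\notin\Br X$.

If $\theta\in\Br X$, then $\theta$ vanishes on $X(\QQ_p)$ for almost all $p$, and
$\prod_DL_D(s)=L(s,\Pic\overline{X})$. By definition,
$$\tau_H=\lim_{s\to1}(s-1)^\rho L(s,\Pic\overline{X})\cdot\tau_\infty
\prod_pL_p(1,\Pic\overline{X})^{-1}\tau_p.$$
So in this case $\lim_{s\to1}(s-1)^\rho\mathcal{Z}(s)
=\prod_D\kappa_D^{-1}\int f\,\ee_\theta\,\mathrm{d}\tau_H$.

Consider a Dirichlet series with non-negative coefficients which converges for
$\re s>1$ and equals $g(s)/(s-1)^\rho$, with $g$ holomorphic near $\re s\geq1$ and
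$g(1)\neq0$. By Delange's theorem \cite{Del54} its summatory function is asymptotic
to $g(1)B\LL^{\rho-1}/(\rho-1)!$. We apply this to the integrands $C+f\ee_\theta$
and $C$, for a large constant $C$, and subtract. The result follows from
Proposition \ref{prop:Picard}.
\end{proof}

\subsection{The spectral decomposition}
Let $f$ be a test function for $S$. We shrink the $\mathsf{K}_p$ with $p\in S$ so
that they fix $f$. Let $U_S$ be the set of $x\in U(\QQ)$ for which $\psi_x$ is
$S$-generic. It is stable under $G(\QQ)$, so the finite sum
\begin{equation} \label{eqn:FB}
F_B(g)=\sum_{x\in U_S}f(gx)\,\one_{H(gx)\leq B}
\end{equation}
is a function on the compact space $G(\Ad)/G(\QQ)$.

Let $\VV$ be the space of real functions on $G(\Ad)/G(\QQ)$ which are left
$\prod_p\mathsf{K}_p$-invariant, and which transform under $G(\RR)$ according to
the trivial representation and the finitely many irreducible representations
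occurring in the span of the translates of $f_\infty$. The compact open group
$\mathsf{K}=G(\RR)\prod_p\mathsf{K}_p$ has finitely many orbits on
$G(\Ad)/G(\QQ)$. So by the Peter--Weyl theorem $\VV$ is a finite-dimensional space
of continuous functions. It contains every $F_B$. Let $\VV_0\subset\VV$ be the
subspace of functions of mean zero. Evaluation at the identity is a linear form on
$\VV_0$, so there is $\eta\in\VV_0$, independent of $B$, such that
\begin{equation} \label{eqn:spectral}
F_B(1)=\int_{G(\Ad)/G(\QQ)}F_B+\int_{G(\Ad)/G(\QQ)}F_B\,\eta.
\end{equation}

We unfold these integrals orbit by orbit, as in \cite{BR95}. For $\eta'\in\VV$ this
gives
\begin{equation} \label{eqn:unfold}
\int F_B\,\eta'=\frac{1}{|\Gamma|}\sum_{h\leq B}\sum_{\varphi}
\int_{G(\Ad)}\eta'(g)\prod_vf_{v,k_v}(g_vx_\varphi)\,\mathrm{d}g.
\end{equation}
Here $\varphi$ runs over the elements of $\Hom(\Gal_\QQ,\Gamma)$ which arise from
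some point $x_\varphi\in U_S$. By the Hasse principle for $G$, if $\varphi$ does
not arise from $U(\QQ)$ then it does not arise from $U(\RR)$, and so
$w^f_\infty(\varphi,0)=0$.

\subsection{The trivial representation}

\begin{proposition} \label{prop:trivial}
We have
$$\int F_B=\Bigg(\alpha(X)\,|\Br X/\Br\QQ|\int_{X(\Ad)^{\Br}}f\,\mathrm{d}\tau_H
+o(1)\Bigg)B\LL^{\rho-1}.$$
\end{proposition}

\begin{proof}
By \eqref{eqn:unfold} with $\eta'=1$, and Lemma \ref{lem:lift} with $w=w^f$,
$$|\Gamma|\int F_B=\Sigma(W^f,B)+O\Bigg(\sum_{b\neq0}\Sigma(W^b,B)\Bigg).$$
By Lemma \ref{lem:local} each $W^b$ is a system of weights. Its function
$\mu_{D,\chi}(\sigma)$ equals $\lambda_{D,\chi}(\sigma)$ if $b(\sigma)$ kills
$[a_D,A]$, and is $0$ otherwise. Let $b\neq0$, and choose $\sigma$ with
$b(\sigma)\neq0$. Commutators generate $Z$, so by \eqref{eqn:span} there is some
$D$ with $K_D=\QQ$ such that $b(\sigma)$ does not kill $[a_D,A]$. For this $D$ and
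all $\chi$ we have $|\mu_{D,\chi}|\leq1$ and $\mu_{D,\chi}(\sigma)=0$. So $W^b$ is
deficient, and Theorem \ref{thm:expansion} gives
$$|\Gamma|\int F_B=\sum_{(\beta,c)\in\Alt(A)\times A_S^\vee}I_{\beta,c}(W^f,B)
+o(B\LL^{\rho-1}).$$
By Proposition \ref{prop:Brauer} and the choice of $S_0$, each element of $\Br_eX$
occurs exactly $|Z|$ times among the $\theta_{\beta,c}$. Since $|\Gamma|=|A||Z|$,
Lemma \ref{lem:integrals} shows that
$$\frac{1}{B\LL^{\rho-1}}\int F_B\ \longrightarrow\
\alpha(X)\sum_{\theta\in\Br_eX}\int_{X(\Ad)}f\,\ee_\theta\,\mathrm{d}\tau_H.$$
Finally, $\sum_\theta\ee_\theta$ is $|\Br_eX|$ times the indicator function of
$X(\Ad)^{\Br}$.
\end{proof}

\subsection{The remaining spectrum}
We now use (A3). The map $Y\to Y/\Gamma$ is \'etale at the generic point of $Y_0$,
and $X\to Y/\Gamma$ is an isomorphism above all points of codimension one. So the
rational map $Y\dashrightarrow X$ is defined and \'etale at the generic point of
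$Y_0$, and takes it to the generic point of some $D_0\in\DD$. We have
$K_{D_0}=\QQ$ and $a_{D_0}=0$. The form $\omega$ has a pole of order
$\kappa_0=\kappa_{D_0}$ along $Y_0$.

Let $Y_0^\circ$ be the set of points of $Y_0$ at which the reduced boundary of $Y$
is smooth. For large $p$, let $\Xi_p$ be the set of $g\in G(\QQ_p)$ which reduce to
a point of $Y_0^\circ$ and meet $Y_0$ with multiplicity one. This set is compact,
bi-invariant under $G(\ZZ_p)$ and disjoint from $G(\ZZ_p)$. The Lang--Weil estimate
gives
\begin{equation} \label{eqn:volXi}
\vol\Xi_p=p^{\kappa_0-r}(1-1/p)\,\#Y_0^\circ(\FF_p)\sim p^{\kappa_0-1}.
\end{equation}
We define a Hecke operator on $\VV_0$ by
$(\mathsf{T}_p\eta')(y)=\int_{\Xi_p}\eta'(gy)\,\mathrm{d}g$.

\begin{lemma} \label{lem:Hecke}
As $p\to\infty$, the following hold.
\begin{enumerate}
\item The $L^2$-operator norm of $\mathsf{T}_p$ on $\VV_0$ is $o(p^{\kappa_0-1})$.
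\item Uniformly in $x\in U(\ZZ_p)$, we have $H_p(gx)=p^{\kappa_0}$ for all
$g\in\Xi_p$ outside a set of volume $O(p^{\kappa_0-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every automorphic character of $G$ is trivial \cite[Prop.~2.1]{STT07}. The adelic
mixing theorem of Gorodnik, Maucourant and Oh \cite{GMO08} therefore states that
$\int\eta_1(gy)\eta_2(y)\,\mathrm{d}y\to0$ as $g\to\infty$ in $G(\Ad)$, for all
$\eta_1,\eta_2\in L^2(G(\Ad)/G(\QQ))$ of mean zero. The sets $\Xi_p$ leave every
compact subset of $G(\Ad)$. As $\VV_0$ is finite-dimensional, (1) follows from
\eqref{eqn:volXi}.

Choose a proper closed subset $R\subset Y_0$ such that, along $Y_0\setminus R$, the
map $Y\dashrightarrow X$ is defined and \'etale, and its image meets the boundary
of $X$ only at smooth points. Write $x=k\Gamma$ with
$k\in G(\ZZ_p^{\mathrm{nr}})$. For $g\in\Xi_p$, the point $gk$ meets $Y_0$ with
multiplicity one. So for large $p$ we have $H_p(gx)=p^{\kappa_0}$, unless $g$
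reduces to a point of $Rk^{-1}$. This is a subvariety over $\overline{\FF}_p$ of
bounded degree and dimension at most $r-2$, so it contains $O(p^{r-2})$ points of
$Y(\FF_p)$. Each of them accounts for volume at most $p^{\kappa_0-r}$.
\end{proof}

\begin{proposition} \label{prop:rest}
We have $\int F_B\,\eta=o(B\LL^{\rho-1})$.
\end{proposition}

\begin{proof}
Let $p_0$ be a large constant which exceeds the primes in $S$. Consider the term
of \eqref{eqn:unfold} attached to $h$ and $\varphi$. Let $\mathscr{P}$ be the
finite set of $p>p_0$ at which $\varphi$ is unramified and $k_p=\kappa_0$. By
Lang's theorem there is $y\in G(\Ad)$ such that the adelic point
$x=yx_\varphi$ has $x_p\in U(\ZZ_p)$ for all $p\in\mathscr{P}$. After replacing $g$
by $gy$, the term becomes
$$J=\int_{G(\Ad)}\eta(gy)\prod_vf_{v,k_v}(g_vx_v)\,\mathrm{d}g.$$
For $p\in\mathscr{P}$ write $f_{p,\kappa_0}(gx_p)=\one_{\Xi_p}(g)+r_p(g)$. By Lemma
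\ref{lem:Hecke}(2),
$$\|r_p\|_{L^1}=w_p^f(\varphi,\kappa_0)-\vol\Xi_p+O(p^{\kappa_0-2}).$$
So if $p_0$ is large enough, then Lemma \ref{lem:Hecke}(1) gives
\begin{equation} \label{eqn:gain}
\|r_p\|_{L^1}+\|\mathsf{T}_p\|\leq w_p^f(\varphi,\kappa_0)-\tfrac12\nu_pp^{\kappa_0-1}.
\end{equation}
This argument is local, so the right hand side is non-negative for every
unramified $\varphi\in\Hom(\Gal_{\QQ_p},\Gamma)$ and every $p>p_0$.

Expand the product over $\mathscr{P}$ in $J$. In the term where $\one_{\Xi_p}$ is
chosen exactly for $p\in\mathscr{P}'$, we first integrate over these $g_p$. This
replaces $\eta$ by $(\prod_{p\in\mathscr{P}'}\mathsf{T}_p)\eta\in\VV_0$. All norms
on $\VV_0$ are equivalent, so the supremum norm of this function is
$O(\prod_{p\in\mathscr{P}'}\|\mathsf{T}_p\|)$, uniformly in $\mathscr{P}'$. We
bound the remaining integrals trivially and sum over $\mathscr{P}'$. This yields
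$$J\ll\prod_vw_v^\flat(\varphi,k_v),$$
where $w^\flat$ is defined as follows. For $v\in S$ it is $w_v^{|f|}$. If $p>p_0$,
$k=\kappa_0$ and $\varphi$ is unramified, then $w_p^\flat(\varphi,k)$ is the right
hand side of \eqref{eqn:gain}. In all other cases $w_p^\flat=w_p^f$.

The $w_v^\flat$ are non-negative and have the properties in Lemma
\ref{lem:invariance}. Lemma \ref{lem:lift} thus gives
$\int F_B\,\eta\ll\Sigma(W^\flat,B)$, where $W^\flat$ is obtained from $w^\flat$ as
in \eqref{eqn:push}. For $p>p_0$, the only difference between
$\widehat{W}_p^\flat$ and $\widehat{W}_p^f$ is that the value at $(0,0;\kappa_0)$
is reduced by $\frac12p^{\kappa_0-1}$. So $W^\flat$ is a system of weights with
$\mu_{D_0,0}=\frac12$. As $a_{D_0}=0$ it is deficient, and Theorem
\ref{thm:expansion} completes the proof.
\end{proof}

\subsection{The asymptotic formula} \label{sec:asymptotic}
Put $\Omega=X(\QQ)\setminus U_{S_0}$. If $x\in\Omega\cap U(\QQ)$, then for some
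$\chi\neq0$ the square class $\chi(\psi_x)$ lies in the finite group
$\ZZ_{S_0}^*/\ZZ_{S_0}^{*2}$. So $x$ lifts to one of finitely many twists of the
geometrically irreducible double covers $G/\ker\chi\to U$, where $\chi$ is viewed
as a character of $\Gamma$. Hence $\Omega$ is thin. We next check that enlarging
$S_0$ makes no difference.

\begin{lemma} \label{lem:change}
For $S\supset S_0$, the number of $x\in U_{S_0}\setminus U_S$ with $H(x)\leq B$ is
$o(B\LL^{\rho-1})$.
\end{lemma}

\begin{proof}
Define $F_B'$ as in \eqref{eqn:FB}, with $f=1$ and with the sum taken over
$U_{S_0}\setminus U_S$. It is non-negative and invariant under the open group
$\mathsf{K}$, so $F_B'(1)\ll\int F_B'$. For $0\neq\chi\in A^\vee$, define a system
of weights $W^{(\chi)}$ for $S_0$ as follows. Start from \eqref{eqn:Wf} with $f=1$,
and replace the value at $(\psi_{a,u},k)$ by $0$ whenever $p\notin S$ and
$\chi(a)=1$. By \eqref{eqn:span} this system is deficient. If $\psi$ is not
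$S$-generic, then some $\chi\neq0$ kills $a_p$ for all $p\notin S$. Unfolding, and
applying Lemma \ref{lem:lift} for $S_0$, we find that
$\int F_B'\ll\sum_{\chi\neq0}\Sigma(W^{(\chi)},B)$. Now apply Theorem
\ref{thm:expansion} for $S_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The variety $X$ is almost Fano by Proposition \ref{prop:Picard}. For the height of
\S\ref{sec:set-up} and a test function $f$, the formula follows from
\eqref{eqn:spectral}, Propositions \ref{prop:trivial} and \ref{prop:rest}, and
Lemma \ref{lem:change}. Test functions span a dense subspace of the continuous
functions on $X(\Ad)$ by the Stone--Weierstrass theorem, and this subspace contains
$1$. So the formula holds for all continuous $f$.

We pass to other heights as in \cite[\S3]{Pey95}. Any anticanonical height has the
form $H'=H/\phi$, where $\phi$ is continuous and positive on $X(\Ad)$, and then
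$\tau_{H'}=\phi\,\tau_H$. We may assume that $f\geq0$. If
$\phi_1\leq\phi\leq\phi_2$ on the support of $f$, for constants $\phi_1,\phi_2$,
then the sum over $H'(x)\leq B$ lies between the sums over $H(x)\leq\phi_1B$ and
over $H(x)\leq\phi_2B$. The formula for $H'$ follows on taking finer and finer
partitions of unity.

For the last assertion we argue as in \cite[\S3.2]{BL19}. A thin set is contained
in a finite union of sets, each of which misses a fixed positive proportion of
$X(\FF_p)$ for infinitely many $p$ \cite[Thm.~3.6.2]{Ser08}. As $\tau_H$ is a
product measure, the closure of a thin set in $X(\Ad)$ has measure zero. By the
weak convergence just proved, its points outside $\Omega$ contribute
$o(B\LL^{\rho-1})$.
\end{proof}

\section{Examples with transcendental Brauer group} \label{sec:examples}

\subsection{The construction of the stabiliser}
We use groups of the kind introduced by Saltman \cite{Sal84} and Bogomolov
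\cite{Bog87}. The defining relation has to be chosen so that the Brauer class is
unramified over $\QQ$, and not only over $\Qb$. Let $A_1=\FF_2^4$ and
$$\varrho=e_1\wedge e_2+e_2\wedge e_3+e_3\wedge e_4,\qquad
Z_1=\textstyle\bigwedge^2A_1/\langle\varrho\rangle.$$
Let $\Gamma_1$ be the set $A_1\times Z_1$ with the product
$$(a,\zeta)(a',\zeta')=\Big(a+a',\ \zeta+\zeta'+\sum_{i<j}a_ia'_j\,e_i\wedge e_j\Big).$$
This is a group of order $2^9$. It is generated by the four involutions $(e_i,0)$,
and its commutator subgroup is the central subgroup $Z_1$. For a field
$K\supset\QQ$, the obstruction to lifting $(t_1,\dots,t_4)\in\HH^1(K,A_1)$ to
$\Gamma_1$ is $\sum_{i<j}(t_i,t_j)\otimes e_i\wedge e_j\in(\Br K)[2]\otimes Z_1$.
So a lift exists if and only if
\begin{equation} \label{eqn:relations}
(t_1,t_2)=(t_2,t_3)=(t_3,t_4),\qquad (t_1,t_3)=(t_1,t_4)=(t_2,t_4)=0.
\end{equation}

\begin{lemma} \label{lem:unramified}
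Let $K$ be a discretely valued field whose residue field $K_0$ has characteristic
$0$. If $t_1,\dots,t_4\in K^*$ satisfy \eqref{eqn:relations}, then $(t_1,t_2)$ has
trivial residue.
\end{lemma}

\begin{proof}
Suppose that the residue is non-trivial on some $\sigma\in\Gal_{K_0}$. Write
$t_i=\pi^{a_i}s_i$, with $\pi$ a uniformiser and $s_i$ a unit. Let
$u_i,\epsilon\in\FF_2$ be the values at $\sigma$ of the quadratic characters
attached to $s_i$ and to $-1$. The residue of $(t_i,t_j)$ takes the value
$$m_{ij}=a_iu_j+a_ju_i+\epsilon a_ia_j$$
at $\sigma$. By \eqref{eqn:relations} we have $m_{12}=m_{23}=m_{34}=1$ and
$m_{13}=m_{14}=m_{24}=0$. Now $m_{ij}$ is the value of a non-degenerate symmetric
bilinear form on the vectors $v_i=(a_i,u_i)$ and $v_j$ of $\FF_2^2$. All four
vectors are non-zero. As $v_3$ and $v_4$ are both orthogonal to $v_1$, they are
equal. This contradicts $m_{23}\neq m_{24}$.
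\end{proof}

\subsection{Proof of Theorem \ref{thm:examples}}
Let $\Gamma=\Gamma_1^m$, and let $X$ be an admissible compactification of
$G/\Gamma$ given by Proposition \ref{prop:existence}. It is unirational, since $G$
is. By Corollary \ref{cor:Br1} we have $\HH^1(\QQ,\Pic\overline{X})=0$, and
$\Br X/\Br\QQ$ embeds in $\Br\overline{X}$.

Let $\varrho_j\in\bigwedge^2A$ be the copy of $\varrho$ in the $j$th factor.
Elements of different factors commute. So by Proposition \ref{prop:Brauer}(3),
every element of $\Br\overline{X}$ comes from an orthogonal sum $\beta$ of
alternating forms on the $m$ factors. By Proposition \ref{prop:Brauer}(1), such a
$\beta$ gives the zero class exactly when $\beta(\varrho_j)=0$ for all $j$. Hence
$\beta\mapsto(\beta(\varrho_j))_j$ embeds $\Br\overline{X}$ in $\FF_2^m$. On the
other hand, the symbol $(t_1,t_2)$ formed from the $j$th factor lies in $\Br X$ by
Lemma \ref{lem:unramified}, and it maps to the $j$th basis vector. We conclude that
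$$\Br X/\Br\QQ\cong\Br\overline{X}\cong(\ZZ/2\ZZ)^m.$$
The asymptotic formula is now Theorem \ref{thm:main} with $f=1$. The set
$X(\Ad)^{\Br}$ is open and closed and $\tau_H$ has full support, so the same
theorem shows that $X(\Ad)^{\Br}$ is the closure of $X(\QQ)$.

Finally, over $\QQ_2$ the tuple $(t_1,t_2,t_3,t_4)=(-1,-5,2,5)$ satisfies
\eqref{eqn:relations}, with $(t_1,t_2)\neq0$. It therefore lifts to a homomorphism
from $\Gal_{\QQ_2}$ to the first factor of $\Gamma$. As $\HH^1(\QQ_2,G)$ is
trivial, this homomorphism comes from a point $x_2\in U(\QQ_2)$. The adelic point
which equals $x_2$ at $2$ and $x_0$ at all other places does not lie in
$X(\Ad)^{\Br}$. \qed

\begin{remark}
Transcendental obstructions to weak approximation on homogeneous spaces with finite
stabilisers were first found by Demarche, Lucchini Arteche and Neftin \cite{DLN17}.
For the varieties above, Theorem \ref{thm:main} shows that the rational points
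outside $\Omega$ are equidistributed in the set which such an obstruction cuts out.
\end{remark}

\end{document}
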